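\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cF}{\mathcal F}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\ind}{\mathbf 1}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Diffusive limit for the `true' self-avoiding walk\\ in three dimensions, started from zero local time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Amit, Parisi and Peliti predicted in 1983 that the \emph{`true' (or myopic) self-avoiding walk} is diffusive above two dimensions. Horv\'ath, T\'oth and Vet\H o confirmed this for continuous-time relatives of the walk, provided that the initial local time is a particular stationary random field.

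We treat the original problem in the physical dimension: the discrete-time walk on $\Z^3$, started with no local time at all. For weak repulsion we prove that the walk is transient and converges to Brownian motion under diffusive scaling. We also show that the local time profile seen from the walker has a limiting empirical law, which is stationary.

The proof is an induction on scales. Counting the encounters of the walk with its past gives no gain in three dimensions. The gain comes from a cancellation between the encounters, which a coupling reduces to the reflection symmetry of the walk.
\end{abstract}

\section{Introduction and background}

The `true' self-avoiding walk of \cite{APP} is a nearest neighbour walk on $\Z^d$ which prefers the sites that it has visited less often. With $\ell(t,y):=|\{0\le s\le t:X(s)=y\}|$, it jumps from $x=X(t)$ to a neighbour $y$ with probability
\begin{equation}\label{law}
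\frac{r(\ell(t,x)-\ell(t,y))}{\sum_{z\sim x}r(\ell(t,x)-\ell(t,z))},
\end{equation}
where $r:\Z\to(0,\infty)$ is non-decreasing. In \cite{APP}, $r(u)=e^{\beta u}$ with $\beta>0$. The self-repelling Brownian polymer of \cite{DR} is a continuum model of the same mechanism. Renormalization group computations \cite{APP,OP} predict:
\begin{enumerate}[--]
\item for $d=1$, displacement of order $t^{2/3}$ and a non-Gaussian limit;
\item for $d=2$, a logarithmic correction to diffusive scaling;
\item for $d\ge3$, diffusive scaling and a Brownian limit.
\end{enumerate}

In one dimension, Ray--Knight methods give limit theorems for variants of the walk \cite{T95,TW,KMMP}. In two dimensions, superdiffusive bounds \cite{TV} and a weak coupling limit \cite{CG} are known for the stationary polymer. Recurrence and transience on trees are studied in \cite{Ng}.

For $d\ge3$ the main results are those of Horv\'ath, T\'oth and Vet\H o. They prove a central limit theorem for the polymer \cite{HTV09}, and for a class of continuous-time versions of \eqref{law} \cite{HTV12}. In both cases the initial local time is drawn from an explicit stationary law (a massless free field or a gradient Gibbs measure), and Kipnis--Varadhan theory is applied in its $L^2$ space. It is pointed out in \cite{HTV09} that an empty initial profile should lead to a different stationary law, which that method does not reach. For the discrete-time walk \eqref{law} no explicit stationary law is available. We know of no earlier proof of diffusivity, or of transience, for this walk on $\Z^3$ with any non-constant $r$.

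Here we prove both, from the empty profile, when the repulsion is weak. We also construct the stationary law selected by the empty profile. The precise statements are in section \ref{s:results}.

We describe the argument informally. Two Brownian paths of diameter $L$ in three dimensions meet at about $L$ places. Each meeting can deflect the later path by a bounded amount, and the sum of these bounds is of the same order as the displacement itself. So the deflections must be shown to cancel. The walk started in empty space is symmetric under $x\mapsto-x$. A piece of the walk which has a past is not, and the symmetry has to be recovered. There are three ingredients.

The first is \emph{locality}. Two walks in different environments can be coupled so that they coincide except near the set where the environments differ. This lets us replace each piece of the old path, away from the other pieces, by an independent piece grown in empty space. The total deflection caused by such a piece has mean exactly zero.

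The second is \emph{recovery}. At every scale there are rare regions about which we know nothing. We therefore prove all estimates in a ball while an adversary governs the walk outside it. A capacity estimate shows that the adversary's influence cannot spread far into the ball.

The third is an \emph{energy inequality}, which bounds the time lost in the rare regions.

Inductions on scales for weak, symmetric perturbations of simple random walk in $d\ge3$ go back to Bricmont and Kupiainen \cite{BK}, Sznitman and Zeitouni \cite{SZ}, and Bolthausen and Zeitouni \cite{BZ}. There the environment is given in advance and has finite range of dependence. Closest to the present work is the theorem of Elboim and Kozma \cite{EK} that weakly once-reinforced random walk is transient and diffusive for $d\ge6$. The use of an adversary to obtain spatial independence is their idea (the ``demon''), and capacity estimates are central to their proof as well. The energy in the third ingredient is the lattice form of the one behind the stationary measure of \cite{HTV09}.

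Section \ref{s:results} states the results. Section \ref{s:steps} defines the objects of the induction and verifies its initial step. Section \ref{s:rw} recalls some random walk estimates. The induction step is carried out in section \ref{s:ind}, and the theorems are deduced in section \ref{s:proof}.

\section{Formal setup and results}\label{s:results}

\subsection{The walk}

From now on $d=3$. We write $B(z,R)$ for the set of lattice points within Euclidean distance $R$ of $z$, and $B(R):=B(0,R)$. An \emph{environment} is a function $\om:\Z^3\to\{0,1,\dots\}$, and a \emph{state} is a pair $(\om,x)$. A \emph{move} from $(\om,x)$ takes the walker to a neighbour $y$, chosen with probability proportional to $r(\om(x)+1-\om(y))$, and adds $1$ to $\om(x)$. The law of the resulting chain is $\bP^\om_x$. The walk \eqref{law} has law $\bP:=\bP^0_0$, and $\om_t(y)=|\{s<t:X(s)=y\}|$.

We call $r$ \emph{$\varepsilon$-weak} if it is non-decreasing and
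\[
r(\lceil1/\varepsilon\rceil)\le(1+\varepsilon)\,r(-\lceil1/\varepsilon\rceil).
\]
The weight $e^{\beta u}$ is $\varepsilon$-weak for all small $\beta\ge0$.

\subsection{Results}

\begin{theorem}\label{t:main}
There is $\varepsilon_0>0$ such that the following hold under $\bP$ for every $\varepsilon_0$-weak $r$.

(i) Almost surely $|X(t)|\to\infty$.

(ii) There is $\sigma\in(0,\infty)$ such that $t\mapsto X(\lfloor Nt\rfloor)/(\sigma\sqrt N)$ converges in law to standard Brownian motion in $\mathbb R^3$, for the topology of uniform convergence on compact intervals.
\end{theorem}

\begin{theorem}\label{t:env}
Under the same assumption, the Markov chain $t\mapsto\om_t(X(t)+\cdot)$ has a stationary probability measure $\mu$ such that, for every bounded $\psi$ depending on finitely many coordinates,
\[
\frac1N\sum_{t<N}\psi\big(\om_t(X(t)+\cdot)\big)\to\int\psi\,d\mu\qquad\text{in $\bP$-probability.}
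\]
\end{theorem}

\noindent\textbf{Remarks.} (1) If time $0$ is not counted in $\ell$, as in \cite{HTV09}, one obtains our walk preceded by one uniform step. So the theorems hold for that convention too.

(2) For $r(u)=e^{\beta u}$, the proof gives $\sigma^2\to1/3$ as $\beta\to0$. We do not estimate $\varepsilon_0$. Strong repulsion, and the Brownian polymer with empty initial profile, are not covered.

\section{Steps and controlled walks}\label{s:steps}

\subsection{Scales and steps}

Put $p=1000$, let $b$ be a large absolute constant, and put $a=1/(1000b)$. Let $\La_0$ be an integer, large depending on $b$, and set
\[
\La_{k+1}=\lceil\La_k^{1+a}\rceil,\quad L_k=\La_0\cdots\La_{k-1},\quad \delta_k=\La_k^{-b},\quad \eta_k=\delta_k^{1/4},\quad n_k=\La_k^{a^2},\quad I_k=\La_k^2\lceil\log^2\La_k\rceil .
\]
Let $\rho_k$ be the least odd integer exceeding $L_k\log^3\La_k$. The number $\varepsilon_0$ is chosen last.

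A \emph{$k$-step} from $(\om,x)$ is the walk run up to a randomized stopping time, defined as follows. In a $0$-step we toss a fair coin before each move and stop on heads. We also stop when the distance from $x$ exceeds $\rho_0-2$.

A $(k+1)$-step consists of consecutive $k$-steps, with endpoints $Y_0=x,Y_1,\dots$. Tile $\Z^3$ by cubes of side $\rho_k$ centred at the points of $x+\rho_k\Z^3$. An index $i\ge1$ is \emph{eligible} if fewer than $n_k$ of the points $Y_0,\dots,Y_{i-1}$ lie in the cube of $Y_i$. If $|Y_i-x|>\rho_{k+1}-2\rho_k$ we stop; this is a \emph{hard stop}. Otherwise, if $i$ is eligible, we stop with probability $\La_k^{-2}$. Eligibility prevents a small trap from using up the clock.

Whatever $r$ and $\om$ are,
\begin{equation}\label{sixth}
\text{a move goes to a neighbour with minimal $\om$ with probability at least $1/6$.}
\end{equation}
Hence, almost surely, if one site is visited infinitely often then all sites are. In particular all steps terminate. A $k$-step stays in $B(x,\rho_k)$ and depends only on $\om$ in this ball. The definition commutes with the symmetries of $\Z^3$.

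Let $Q_k(\om,x,\cdot)$ be the law of the endpoint. Put $g_k:=Q_k(0,0,\cdot)$ and $l_k^2:=\sum_y|y|^2g_k(y)$. Let $p_t$ be the transition kernel of the rate one continuous-time simple random walk, and put
\[
\gamma_l:=\int_0^\infty p_t\,e^{-t/l^2}l^{-2}\,dt .
\]
Total variation distance is denoted by $\|\cdot\|$.

\subsection{Two measures of the effect of the environment}

The first is
\[
d_k(\om,x):=\|Q_k(\om,x,\cdot)-g_k(\cdot-x)\| .
\]
The second, $f_k$, will bound the failure of locality. Let $f_0(\om,x)$ be the total variation distance between the law of the path of a $0$-step and the same law for constant $r$. Call a $(k+1)$-step \emph{irregular} if, among its first $I_k$ substeps,
\begin{enumerate}[--]
\item some substep starts in a state with $d_k>\eta_k^3$, or
\item the starting points of the substeps with $f_k>\eta_k$ cannot be covered by $\log^2\La_k$ balls of radius $\rho_k$.
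\end{enumerate}
Put $f_{k+1}(\om,x):=\La_k^3\eta_k^3+\bP^\om_x(\text{irregular})$. Both $d_k$ and $f_k$ depend only on $\om$ in $B(x,\rho_k)$.

Two $k$-steps, from $(\om,x)$ and $(\om',x)$, are \emph{matched} if they have the same endpoint and their final environments differ only within distance $\rho_k/n_k$ of the set $\{\om\ne\om'\}$.

\subsection{Controlled walks}

Fix $k$ and $z$, and let $B=B(z,20\rho_k)$. A \emph{controlled walk} for $B$ is an adapted sequence of states which starts outside $B$, with $\om=0$ on $B$, and obeys the following rules.
\begin{enumerate}[--]
\item When the walker is in $B$, it makes a move with the usual conditional law.
\item When it is outside $B$, a controller may change $\om$ outside $B$ at will. The controller may put the walker at any site which is outside $B$ or has a neighbour outside $B$.
\item At most twice, at any time, the controller may instead \emph{relocate} the walker to an arbitrary site, leaving $\om$ unchanged.
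\end{enumerate}
A controlled walk for a ball is also one for each ball inside it. The walk $\bP$ is a controlled walk for every ball, with one relocation at the start.

A \emph{visit} begins when the walker is in $B(z,\rho_k)$ for the first time, or for the first time since it was last outside $B(z,4\rho_k)$. Let $D_z$ and $F_z$ be the suprema of $d_k$ and $f_k$ over all states of the process in which the walker is in $B(z,5\rho_k)$ and at most $n_k$ visits have begun. We also use these letters for the running suprema.

\begin{lemma}\label{l:prod}
Suppose that for every controlled walk $\bP(D_z>t)\le\pi$. If a process is a controlled walk for each of $j$ disjoint balls $B(z_i,20\rho_k)$, then $\bP(D_{z_i}>t\text{ for all }i)\le\pi^j$. The same holds for $F$.
\end{lemma}

\begin{proof}
For one ball, record the environment on the ball and its outer boundary, the position, the numbers of relocations and visits, whether the walker has been outside $B(z,4\rho_k)$ since the last visit began, and whether $D_z>t$ has occurred. These data take countably many values. Let $V_z$ be the supremum, over all continuations from the current data, of the probability of $D_z>t$. Then $V_z$ does not increase under an action of the controller, and it does not increase on average under a move in the ball.

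Each transition of our process is a move in at most one of the balls. For the other balls it is an admissible action, whatever its outcome. So $\prod_iV_{z_i}$ is a supermartingale, with initial value at most $\pi^j$.
\end{proof}

\subsection{The inductive statement}

We say that $(\mathrm H)_k$ holds if:
\begin{enumerate}[(H1)]
\item $\|g_k-\gamma_{l_k}\|\le\eta_k^3$ and $|l_k/L_k-1|\le\sum_{j\le k}\eta_j$.
\item For every controlled walk and every $t>0$, $\bP(D_z>t)\le(\delta_k/t)^p$.
\item For every controlled walk, $\bP(F_z>\eta_k)\le\eta_k$.
\item For all $\om,\om',x$, the two $k$-steps can be coupled so that they are matched with probability at least $1-f_k(\om,x)-f_k(\om',x)$.
\end{enumerate}

\begin{proposition}\label{p:ind}
If $b$ and then $\La_0$ are large enough, then $(\mathrm H)_k$ implies $(\mathrm H)_{k+1}$ for all $k$ and $r$. It also implies that, at level $k+1$,
\begin{equation}\label{calm}
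\bP\big(D_z>\La_{k+1}^{-1/4}\big)\le\exp(-c\log^2\La_k)\quad\text{for every controlled walk.}
\end{equation}
\end{proposition}

\begin{lemma}\label{l:base}
Given $\La_0$ large, $(\mathrm H)_0$ holds if $\varepsilon_0$ is small enough.
\end{lemma}

\begin{proof}
Identical paths are matched, which gives (H4). For constant $r$, the law $g_0$ is within $e^{-c\rho_0}$ of $\gamma_1$. So (H1) holds for small $\varepsilon_0$.

Let $x\sim y$ be sites of $B':=B(z,6\rho_0)$. As long as $\om(y)<M$, there can be at most $6M+3$ moves from $x$ to a minimal neighbour. By \eqref{sixth}, it is therefore arbitrarily unlikely that $\om(x)$ reaches a large enough value while $\om(y)<M$. Chain this along paths in $B'$. We find constants $M_1<M_2<\dots<M_J$, with $J=2\lceil n_0\rceil+3$, independent of $r$ and of the controller, such that with probability at least $1-\delta_0^p$,
\[
\max_{B'}\om\ge M_{j+1}\ \Longrightarrow\ \min_{B'}\om>M_j\qquad\text{at all times and for all $j<J$.}
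\]
On this event every site of $B'$ is occupied while the maximum grows from $M_j$ to $M_{j+1}$. So more than $n_0$ visits begin before the maximum exceeds $M_J$. On environments bounded by $M_J$, both $d_0$ and $f_0$ tend to $0$ uniformly as $\varepsilon_0\to0$. This gives (H2) and (H3).
\end{proof}

\section{Random walk estimates}\label{s:rw}

In this section and the next we fix $k$, assume $(\mathrm H)_k$, and drop the index $k$. A prime on a scale parameter, or on $g$, $d$, $f$, refers to level $k+1$. We put
\[
\gamma=\gamma_l,\qquad L=\La l,\qquad q=\La^{-2},\qquad \vt=\delta\La^{1/100}.
\]
The notation $A\lesssim A'$ means $A\le K(\log\La)^KA'$, with $K$ depending only on $b$. Thus $\rho\lesssim l$ and $\rho'\lesssim L$. In an expression $\La^C$, the exponent is an absolute constant which does not depend on $b$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $\exp(-c\log^2\La)$, with $c>0$ depending only on $b$. Polynomially many such events hold together w.o.p.

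A \emph{$\gamma$-walk} is a random walk with step law $\gamma$. Equivalently, it is simple random walk observed at the points of a Poisson process of rate $l^{-2}$. Facts (W1)--(W3) follow from the usual estimates for simple random walk \cite{LL}. Here $\nabla$ denotes lattice differences.

\begin{enumerate}[(W1)]
\item $\sum_y|\nabla^jp_t(y)|\le Ct^{-j/2}$ for $j\le3$. For $i\ge3$, $\gamma^{*i}\le Cl^{-3}i^{-3/2}$ and $|\nabla\gamma^{*i}|\le Cl^{-4}i^{-2}$.

\item The Green function of the $\gamma$-walk is at most $\ind_{x=y}+Cl^{-2}(1+|x-y|)^{-1}$. For the walk killed outside $B(z,R)$, $R\ge\rho$, it is at least $c/(l^2R)$ when $x,y\in B(z,0.9R)$. A ball of radius $R$ at distance $s$ is hit with probability at most $CR/s$.

\item Call a family of points \emph{thin} if, for all $s\ge1$, every ball of radius $s\rho$ contains $\lesssim s^2$ of them, counted with multiplicity. W.o.p.\ the first $\La^4$ points of a $\gamma$-walk are thin, and any $j$ consecutive ones have diameter at most $Cl(\sqrt j\log\La+\log^2\La)$. W.o.p.\ the walk leaves $B(20\rho')$ in $\lesssim\La^2$ steps.
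\end{enumerate}

We use the following principle repeatedly. Suppose that from any stopping time a count increases by more than $K$ with conditional probability at most $1/2$. Then it is $\lesssim K+1$ w.o.p. Together with (W1)--(W3) it gives:

\begin{enumerate}[(W4)]
\item Let $S$ be thin, and let $(Y_i)$ be a $\gamma$-walk with any starting point. For $i\le\La^4$, the point $Y_i$ is within $30\rho$ of $S$ with probability $\lesssim(i+1)^{-1/2}$. W.o.p.\ this happens for $\lesssim\sqrt\La$ indices $i\le\La$. For $S'\subset S$, the expected number of $i$ with $Y_i$ within $30\rho$ of $S'$ is $\lesssim\sqrt{|S'|}$.
\end{enumerate}
For the first claim, only $\lesssim i+1$ points of $S$ are within typical reach, and each is approached with probability $\lesssim(i+1)^{-3/2}$. For the last, splitting at distance $s\rho$ gives the bound $s+|S'|/s$.

Finally, Freedman's inequality \cite{Fr} states that a martingale with increments bounded by $K$ exceeds $t$ in absolute value, at a time when its predictable variance is at most $V$, with probability at most $2\exp(-t^2/(2V+2Kt))$. A standard consequence is:
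\begin{enumerate}[(W5)]
\item If $\xi_1,\xi_2,\dots\in[0,K]$ are adapted, then w.o.p., for all $m$, each of $\sum_{e\le m}\xi_e$ and $\sum_{e\le m}\bE(\xi_e\mid\cF_{e-1})$ is at most twice the other plus $CK\log^2\La$.
\end{enumerate}

\section{Proof of the induction step}\label{s:ind}

In this section a \emph{step} is a $k$-step.

\subsection{Locality}

We always couple two steps from $(\om,x)$ and $(\om',x)$ as follows. If $\om=\om'$ on $B(x,\rho)$, the steps are identical. Otherwise we keep the matched part of the coupling in (H4), and couple the remaining parts of the two laws so that the endpoints agree as often as possible. Removing the matched part does not change the difference of the endpoint laws. Hence, in this one coupling,
\begin{equation}\label{both}
\bP(\text{not matched})\le f(\om,x)+f(\om',x),\qquad
\bP(\text{different endpoints})\le d(\om,x)+d(\om',x).
\end{equation}

A \emph{run} is a sequence of consecutive steps, and its \emph{skeleton} is the sequence of their starting points and endpoints. A state is \emph{good} if $d\le\eta$ and $f\le\eta$. The \emph{risk} $\kappa$ of a run is the probability that one of its steps starts in a state which is not good.

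\begin{lemma}\label{l:runs}
For runs of at most $\La^4$ steps the following hold.

(a) The skeleton can be coupled with a $\gamma$-walk so that, with probability at least $1-\La^C\eta$, they agree up to the first state which is not good.

(b) Consider runs from $(\om,x)$ and $(\om',x)$, with risks $\kappa$ and $\kappa'$, and let $Z=\{\om\neq\om'\}$. They can be coupled so that, with probability at least $1-\kappa-\kappa'-\La^C\eta$, the skeletons coincide, the environments after each step differ only within $\rho$ of $Z$, and all steps starting farther than $2\rho$ from $Z$ are identical.

(c) Make a run from the empty environment, and then a second run from a deterministic site in the resulting environment. With probability at least $1-\La^C\eta$, all steps start in good states.
\end{lemma}

\begin{proof}
Part (a) is immediate from (H1).

For (b), by \eqref{both}, (a) and (W3), we may assume that all steps are matched and that the skeleton is thin. Trace a site of disagreement back to the step that created it, then to the nearby disagreement that preceded that step, and so on. This gives a chain of sites $y_0\in Z,y_1,\dots,y_m$ with $|y_j-y_{j-1}|\le\rho/n$, in which $y_1,\dots,y_m$ lie within $\rho$ of the starting points of distinct steps. If the chain left $B(y_0,\rho)$, at least $\lfloor n\rfloor$ steps would start in $B(y_0,2\rho)$. This contradicts thinness.

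For (c), only $\La^C$ points $z\in\rho\Z^3$ are within reach. By (H2) and (H3) we may assume $D_z,F_z\le\eta$ for all of them. By (a) we may assume that the skeletons are thin up to the first state which is not good. Each visit to $z$ begins during a different step starting in $B(z,2\rho)$. So fewer than $n$ visits to any $z$ have begun at that moment, and the state is good after all.
\end{proof}

\begin{proof}[Proof of (H4) at level $k+1$]
Couple the substeps as above, with common stopping coins. Apart from an event of probability at most $f'(\om,x)+f'(\om',x)$, the following hold:
\begin{enumerate}[--]
\item neither $(k+1)$-step is irregular;
\item the two skeletons agree with each other and with a $\gamma$-walk, and are thin;
\item there are at most $I$ substeps;
\item at most $\log\La$ substeps at which both values of $f$ are at most $\eta$ are unmatched.
\end{enumerate}
Indeed, the second item costs $4I\eta^3$ and a negligible term. The third holds w.o.p., since all indices of a thin skeleton are eligible. The fourth fails with probability at most $(2I\eta)^{\log\La}$.

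On this event only $\lesssim1$ substeps are unmatched. Each of them creates disagreement only within $2\rho$ of an existing disagreement. In the chain of the previous proof there are now $\lesssim1$ links of length at most $2\rho$. Each stretch of the other links stays within $\rho$ of its beginning. So the disagreement spreads by a distance $\lesssim\rho$, which is less than $\rho'/n'$.
\end{proof}

\subsection{Recovery}

Consider a controlled walk for $B(20\rho')$, stopped at the latest when more than $2n'$ of its level $k+1$ visits have begun. We call these \emph{big visits}. Cut the trajectory into steps, by beginning a step whenever the walker is in $B(19\rho')$ and none is in progress. A step is \emph{abandoned} at a relocation, and we allow one further abandonment at a stopping time. An abandoned step is completed on an auxiliary copy of the walk. Thus every step has its usual law given the past.

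A \emph{centre} is a point $z\in\rho\Z^3\cap B(15\rho')$; there are $\lesssim\La^3$ of them. Let $N_z$ be the number of steps begun so far in $B(z,2\rho)$. As above, the number of visits to $z$ is at most $N_z$. So
\begin{equation}\label{dom}
d\le D_z\ \text{ and }\ f\le F_z\quad\text{at every step begun in $B(z,5\rho)$ while $N_z\le n$.}
\end{equation}
A centre is \emph{full} when $N_z\ge n/2$, and \emph{exceptional} when $D_z>\vt$. Put $D^*=\max_zD_z$. By (H2), a given centre is exceptional with probability at most $\La^{-10}$. By Lemma \ref{l:prod} and a union bound over $\lceil\log\La\rceil$-tuples of well separated centres,
\begin{equation}\label{few}
\text{w.o.p.\ at most $C\log\La$ centres ever have $D_z>\vt$ or $F_z>\eta$.}
\end{equation}

The controller can make centres full near the boundary, and full centres give us no information. The next lemma limits the spread of this region.

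\begin{lemma}\label{l:few}
W.o.p.\ fewer than $\sqrt n$ centres in $B(11\rho')$ become full.
\end{lemma}

\begin{proof}
Stop the process if this number reaches $\sqrt n$; it is then at most $2\sqrt n$.

\emph{Excursions.} Call a centre \emph{open} if it is neither full nor exceptional. An excursion $e$ begins whenever a step starts in $B(z,2\rho)$ for an open $z$ and no excursion is in progress. Let $V_e$ be the union of the balls $B(z,5\rho)$ over the centres open at that moment. Start a $\gamma$-walk $W^e$ at the position of the walker, kill it on leaving $V_e$, and couple the steps of the walker with those of $W^e$. The excursion ends when $W^e$ is killed. It ends \emph{prematurely} at an abandonment, at the end of the process, at a step with $d>\vt$, or when the two endpoints differ. In these cases $W^e$ continues alone.

There are at most $\La^4$ excursions, since each increases $N_z$ for an open $z$. W.o.p.\ each $W^e$ is thin and has at most $\La^3$ steps. Then the centres open at the start of an excursion keep $N_z\le n$ throughout it. By \eqref{dom}, a step with $d>\vt$ makes one of them exceptional. At any other step the endpoints differ with conditional probability at most $\vt+\eta$. With \eqref{few}, it follows that w.o.p.\ only $\lesssim1$ excursions end prematurely.

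Let $\Gamma_e(x)$ be the expected number of visits of $W^e$ to $x$, given the past at the start of $e$. Put $\Gamma=\sum_e\Gamma_e$. At the final time define three unions of balls $B(z,2\rho)$:
\begin{enumerate}[--]
\item $U$, over the full centres which are not exceptional;
\item $U_0$, over those of them which lie in $B(11\rho')$;
\item $U'$, over the exceptional centres.
\end{enumerate}
The set $V:=B(14\rho')\setminus(U\cup U')$ is contained in every $V_e$.

\emph{A lower bound for $\Gamma$.} Let $z$ be full and not exceptional. Its first $n/2$ steps belong to excursions at whose start $z$ was open. By (W5), the sum of $\Gamma_e(B(z,2\rho))$ over such excursions is at least $cn$, w.o.p. For each of them $B(z,5\rho)\subset V_e$. The Markov property at the first entrance to $B(z,2\rho)$ and (W2) then give $\Gamma_e(x)\gtrsim l^{-3}\Gamma_e(B(z,2\rho))$ for all $x\in B(z,2\rho)$. Hence $\Gamma\gtrsim nl^{-3}$ on $U$.

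Now let $y\in V$. Decompose paths to $y$ at their last visit to $U$, keep those which stay in $V$ afterwards, and use the symmetry of $\gamma$. This gives
\begin{equation}\label{last}
\Gamma(y)\gtrsim nl^{-3}\,P_y(\text{the first point outside $V$ is in $U$}),
\end{equation}
where $P_y$ is the law of the $\gamma$-walk from $y$.

Suppose the number of full centres in $B(11\rho')$ has reached $\sqrt n$. Then $U_0$ consists of $m$ balls with bounded overlap, where $\sqrt n/2\le m\le2\sqrt n$. By (W2), the expected number of visits to $U_0$ is $\lesssim m^{2/3}$ from any point. From $y\in B(\rho')$, before leaving $B(14\rho')$, it is $\gtrsim m/\La$. So from $y$ the set $U_0$ is hit before that time with probability $\gtrsim m^{1/3}/\La$.

Averaging (W2) over $y$, we find a set $A$ containing half of the points of $B(\rho')$ on which
\[
P_y(\text{hit }U')\lesssim1/\La,\qquad P_y(\text{hit }U_0\cup U')\le1/2 .
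\]
For $y\in A$ the probability in \eqref{last} is $\gtrsim m^{1/3}/\La$. Therefore
\begin{equation}\label{low}
\Gamma(A)\gtrsim\La^2n^{7/6}.
\end{equation}

\emph{An upper bound.} Let $E_e$ be the event that $W^e$ visits $B(\rho')$ and later jumps out of $B(4\rho')$, not after its killing. From any point of $A$ the second part of this has probability at least $1/2$. So $\Gamma_e(A)\lesssim\La^2\,\bP(E_e\mid\text{past})$. An excursion for which $E_e$ holds either completes a big visit or ends prematurely. By (W5), w.o.p.\ $\Gamma(A)\lesssim\La^2n'\lesssim\La^2n^{1+a}$. This contradicts \eqref{low}.
\end{proof}

\begin{lemma}\label{l:none}
W.o.p., as long as $D^*\le\La^{-1/4}$, no centre in $B(9\rho')$ is full and at most $\La^2n^3$ steps begin in $B(8\rho')$.
\end{lemma}

\begin{proof}
Put $s=\rho'/n$ and fix $R\in[9\rho',10\rho']$. Watch the process until a centre in $B(R)$ becomes full, or $D^*>\La^{-1/4}$, or the bound in \eqref{few} is violated.

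A \emph{trial} begins when a step starts in $B(R-2s)$ and no trial is in progress. It ends when a step ends outside $B(R-\rho)$. At most four trials are cut short, by an abandonment or by the end of the watch. At most three begin deeper than $\rho$ inside $B(R-2s)$.

During a trial $d\le\La^{-1/4}$ by \eqref{dom}, and $d\le\vt$ outside $\lesssim1$ balls of radius $\rho$. A thin skeleton has $\lesssim1$ points in these balls. So from any of its steps, the rest of a trial can be coupled with a $\gamma$-walk with conditional probability of a mismatch $\lesssim\La^{-1/4}$. We draw three conclusions, each valid w.o.p.

First, by the gambler's ruin estimate, a trial completes a big visit or is cut short with conditional probability at least $cs/\rho'=c/n$. By (W5) there are $\lesssim nn'\lesssim n^{5/2}$ trials.

Second, by (W3) and the principle preceding (W4), each trial has $\lesssim\La^2$ steps, of which $\lesssim1$ begin in any given ball $B(z,2\rho)$.

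Third, let $z\in B(R-3s)$. Apart from the seven trials set aside above, a trial reaches $B(z,2\rho)$ with conditional probability $\lesssim\rho/s+\La^{-1/4}\lesssim\La^{-1/4}$. By (W5), $\lesssim1$ trials do so. Hence $N_z\lesssim1$ during the whole watch.

Thus the first full centre in $B(R)$ lies outside $B(R-3s)$. Apply this to $R=9\rho'+4js$, $0\le j\le n/4$. If a centre in $B(9\rho')$ were full while $D^*\le\La^{-1/4}$, each of these disjoint shells would contain a full centre. This contradicts Lemma \ref{l:few}. The bound on the number of steps follows from the first two conclusions with $R=9\rho'$.
\end{proof}

\begin{corollary}\label{c:risk}
Let $\tau$ be a stopping time at which the walker is in $B(8\rho')$ and at most $n'$ big visits have begun. The risk $\kappa$ of a run of $I$ steps from the state at time $\tau$ satisfies $\bE(\kappa;\tau<\infty)\le\La^C\eta$.
\end{corollary}

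\begin{proof}
Continue the controlled walk after $\tau$ by this run, until its first state which is not good. By Lemma \ref{l:runs}(a) and (W3) we may assume that it stays within $\rho'/2$ of its start. It then adds at most one big visit. By (H2) and (H3) we may assume that $D_z,F_z\le\eta$ for all centres. Now apply Lemma \ref{l:none} and \eqref{dom}.
\end{proof}

For the rest of this section, $\tau$ is a stopping time at which the walker is in $B(5\rho')$ and at most $n'$ big visits have begun. We write $(\om,x)$ for the state at time $\tau$, and all quantities are taken to be zero on $\{\tau=\infty\}$. At time $\tau$ we abandon the current step and make a $(k+1)$-step, with skeleton $Y_0=x,\dots,Y_\nu$. It adds at most one big visit, so the above lemmas apply to the extended process.

\begin{proof}[Proof of (H3) at level $k+1$]
By Lemma \ref{l:none}, \eqref{dom} and \eqref{few}, this $(k+1)$-step is w.o.p.\ not irregular unless $D^*>\eta^3$. By (H2) it is therefore irregular with probability at most $\eta^3$. So $\bE f'(\om,x)\le2\La^3\eta^3\le\eta'^2$. Take for $\tau$ the first admissible time with $f'>\eta'$ and use Markov's inequality.
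\end{proof}

\subsection{First order expansion}

For a law $h$ put $K_h=q\sum_{j\ge0}(1-q)^jh^{*j}$. Then $\gamma*K_\gamma=\gamma_L$ and $\|K_g-K_\gamma\|\le\La^2\eta^3$, and the resolvent identity gives
\[
g*K_g-\gamma_L=\La^2\,K_g*K_\gamma*(g-\gamma).
\]
The moments of $g-\gamma$ up to order two vanish, by symmetry and the choice of $l$. Also $\sum_y|y|^3|g-\gamma|(y)\lesssim\eta^3l^3$. By Taylor's formula and (W1), $\|p_t*(g-\gamma)\|\lesssim\eta^3\min(1,l^3t^{-3/2})$.

The measure $K_\gamma*K_\gamma$ is a mixture of the $p_t$. The mixing law has an atom $q^2$ at $0$ and density at most $(tL^{-4}+2qL^{-2})e^{-t/L^2}$. Integrating, we get
\begin{equation}\label{geo}
\|g*K_g-\gamma_L\|\lesssim\eta^3/\La+\La^4\eta^6\lesssim\eta^3/\La .
\end{equation}

Let $|\varphi|\le1$, and put
\[
u=K_g*\varphi,\qquad v=g*u,\qquad w=\int_{l^2}^\infty(p_t*\varphi)\,e^{-t/L^2}L^{-2}\,dt .
\]
Then $u-v=q(\varphi-v)$. By \eqref{geo} and (W1),
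\begin{equation}\label{smooth}
|u-w|+|v-w|\lesssim q,\qquad|\nabla w|\lesssim L^{-1},\qquad|\nabla^2w|\lesssim L^{-2}.
\end{equation}
For a state with position $y$, let $\mathbf m$ be the mean displacement of a step, and let $\xi$ be the mean of $u(\text{endpoint})-v(y)$. Both vanish when the endpoint law is $g(\cdot-y)$. So \eqref{smooth} gives
\begin{equation}\label{xi}
|\mathbf m|\lesssim d\,l,\qquad|\xi|\lesssim d/\La,\qquad|\xi-\mathbf m\cdot\nabla w(y)|\lesssim d\,q .
\end{equation}
Put $\bar\xi=\xi\ind\{d\le\vt\}$ and $\bar{\mathbf m}=\mathbf m\ind\{d\le\vt\}$. A subscript $i$ denotes the value at the start of step $i$ of a run. For a run of $I$ steps define
\[
H(\om,x):=\sum_{i<I}(1-q)^i\,\bE^\om_x\bar\xi_i,\qquad\text{so that}\quad|H|\lesssim\La\vt .
\]

\begin{lemma}\label{l:exp}
The random variable $\sup_\varphi|\bE^\om_x\varphi(Y_\nu)-v(x)-H(\om,x)|$ has $L^p$ norm at most $\delta\La^{-1/2}$. Moreover, w.o.p.\ $\sup_\varphi|\bE^\om_x\varphi(Y_\nu)-v(x)|\le\La^{-1/2}$.
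\end{lemma}

\begin{proof}
Write $\bE_\tau$ and $\bP_\tau$ for conditioning on the past at time $\tau$. Telescoping $v$, and averaging over the stopping coins, we get
\begin{gather*}
\bE_\tau\varphi(Y_\nu)-v(x)=\bE_\tau\sum_{i<\nu}W_i+O\big(\bP_\tau(\text{hard stop})\big),\\
W_i:=v(Y_{i+1})-v(Y_i)+(u-v)(Y_{i+1})\ind\{i+1\text{ eligible}\}.
\end{gather*}
Call step $i$ \emph{tame} if the centre nearest to $Y_i$ is not yet full, and \emph{wild} otherwise. Each centre accounts for at most $n$ tame steps, and \eqref{dom} applies to them. Write
\[
\sum_{i<\nu}W_i=\sum_{\text{tame}}\big(u(Y_{i+1})-v(Y_i)\big)+R .
\]
The sum over tame steps has the same conditional mean as $\sum_{\text{tame}}\xi_i$. There are always at most $\La^4$ tame steps and at most $\La^4$ eligible indices. Telescoping over stretches of wild steps gives $|R|\le\La^C$.

Now work on the event where \eqref{few} and Lemmas \ref{l:few} and \ref{l:none} hold. A wild step, or an index which is not eligible, occurs only within $2\rho$ of a full centre. So $R=0$ unless $D^*>\La^{-1/4}$.

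In any case, $\lesssim n^{3/2}$ tame steps and $\lesssim n^{3/2}$ eligible indices occur within $4\rho$ of the full centres in $B(11\rho')$. Hence there are $\lesssim n^{3/2}$ maximal stretches of wild steps. Each stays near a connected cluster of full centres, so its displacement is $\lesssim\sqrt n\,\rho$. By \eqref{smooth}, \eqref{xi} and \eqref{few},
\begin{equation}\label{rem}
|R|\lesssim n^2\La^{-1}\ind\{D^*>\La^{-1/4}\},\qquad\sum_{\text{tame}}|\xi_i-\bar\xi_i|\lesssim n\La^{-1}D^* .
\end{equation}

W.o.p.\ there is no hard stop. Indeed, w.o.p.\ at most $I$ eligible indices occur, and hence at most $2I$ tame steps. For these $\sum d_i\lesssim n$. So their total drift is $\lesssim nl$ and their total conditional variance is at most $3Il^2$. The wild steps displace the walker by $\lesssim n^2l$. Since $\rho'^2\ge cIl^2\log^4\La$, Freedman's inequality gives the claim.

Let $\mathcal N$ be the union of the negligible events excluded so far. We have shown that, uniformly in $\varphi$,
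\begin{equation}\label{exp1}
\Big|\bE_\tau\varphi(Y_\nu)-v(x)-\bE_\tau\sum_{\text{tame}}\bar\xi_i\Big|\lesssim n^2\La^{-3/4}\,\bE_\tau D^*+\La^C\bP_\tau(\mathcal N).
\end{equation}
As $D^*\le1$ and $|\sum_{\text{tame}}\bar\xi_i|\le\La^4\vt$, the second assertion follows from Markov's inequality. By (H2), $\|D^*\|_p\lesssim\La^{3/p}\delta$. So the right side of \eqref{exp1} has $L^p$ norm $\lesssim n^2\La^{-3/4+3/p}\delta$.

It remains to compare $\bE_\tau\sum_{\text{tame}}\bar\xi_i$ with $H$. If the first $I$ points of the skeleton are as in (W3), then $\nu\wedge I$ is decided by the independent coins alone. If no centre in $B(9\rho')$ is full, all steps are tame. So the difference is at most
\[
\La^C\vt\,\big(\kappa+\eta+\bP_\tau(\text{a centre in $B(9\rho')$ becomes full})\big).
\]
The bracket is bounded, and it has mean at most $\La^C\eta$ by Corollary \ref{c:risk} and Lemma \ref{l:none}. So this error has $L^p$ norm at most $\La^C\vt(\La^C\eta)^{1/p}$, which is less than $\delta/\La$ when $b$ is large.
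\end{proof}

\subsection{Cancellation}

Only the steps near the old path contribute to $H(\om,x)-H(0,x)$. There are about $\La$ of them, each of size $\vt/\La$. The next lemma improves on the resulting bound $\vt$.

\begin{lemma}\label{l:can}
With probability at least $1-\La^C\sqrt\eta$,
\[
\sup_\varphi|H(\om,x)-H(0,x)|\le\vt\La^{-1/25}.
\]
\end{lemma}

\begin{proof}
In this proof $\lesssim$ may also hide a bounded power of $n$, and this applies to the definition of thin sets as well. Errors of size $\La^C\sqrt\eta\,\vt$ are called negligible.

\emph{Part 1: the past.} A \emph{strand} begins with any step that starts in $B(7\rho')$ before $\tau$ and does not belong to an earlier strand. It is a succession of \emph{segments} of $\La$ steps. It ends when a segment ends outside $B(8\rho')$, or at an abandonment. At most three segments are \emph{broken} in the second way, and we complete them on an auxiliary copy. The part of $\om$ in $B(7\rho'-\rho)$ was deposited by the segments. The rest of $\om$ is too far away to matter below.

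Let $x_\alpha$ be the starting point of segment $\alpha$, and $S_\alpha$ the family of starting points of its steps. The \emph{twin} of $\alpha$ is a run of $\La$ steps from $(0,x_\alpha)$, coupled with $\alpha$ by Lemma \ref{l:runs}(b). Given everything that precedes $\alpha$, it has exactly the law of a run in the empty environment. Let $\om^\alpha$ be the environment which the twin leaves. Call the twin \emph{proper} if
\begin{enumerate}[--]
\item its skeleton has diameter at most $\sqrt\La\rho$, and
\item the risk of a run of $\La$ steps from $(\om^\alpha,y)$, averaged over $y\in B(x_\alpha,3\La\rho)$, is at most $\sqrt\eta$.
\end{enumerate}
Outside an event of probability $\La^C\sqrt\eta$ the following hold.
\begin{enumerate}[(P1)]
\item The run of $I$ steps from $(\om,x)$ has risk at most $\sqrt\eta$. All twins are proper, and all their couplings succeed.
\item There are $\lesssim\La$ segments, and $S:=\bigcup_\alpha S_\alpha$ is thin.
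\item Let $S'$ consist of the points of $S$ which lie in a broken segment or within $20\rho$ of another segment. Then $|S'|\lesssim\La^{3/2}$.
\end{enumerate}
To see this, apply Corollary \ref{c:risk} at $\tau$ and at the start of each of the first $\La^2$ segments. With Lemma \ref{l:runs}, it gives (P1) for these segments, and it lets us replace their skeletons by pieces of $\gamma$-walks. Each strand then completes a big visit with conditional probability at least $c$, unless it is broken. So there are $\lesssim1$ strands, and (W3) gives (P2). In particular there are fewer than $\La^2$ segments. By (W4), each segment has $\lesssim\sqrt\La$ points within $20\rho$ of earlier segments. Together with thinness this gives (P3).

From now on we fix a past with these properties. We call the runs of $I$ steps from $(\om,x)$ and $(0,x)$ the \emph{test runs}, and divide them into \emph{blocks} of $\La$ steps. Their skeletons are $\gamma$-walks up to negligible errors.

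\emph{Part 2: three kinds of steps.} Let $\chi^\alpha_i$ be the indicator that $Y_i$ is within $3\rho$ of $S_\alpha$, and put $I_0=\La\lceil\La^{0.9}\rceil$. Step $i$ of a test run is
\begin{enumerate}[--]
\item \emph{far} if $\chi_i^\alpha=0$ for all $\alpha$;
\item \emph{clean for $\alpha$} if $\alpha$ is unbroken, $\chi_i^\alpha=1$, $i\ge I_0$, and $Y_i$ is farther than $10\rho$ from all other $S_{\alpha'}$ and from the starting points of the steps in earlier blocks;
\item \emph{mixed} otherwise.
\end{enumerate}
By (W4), the expected number of steps which are not far is $\lesssim\La$. By thinness, $\sum_\alpha\chi_i^\alpha\lesssim1$.

The expected number of mixed steps is $\lesssim\La^{0.95}$. Indeed, by (W4), those with $i<I_0$ contribute $\lesssim\sqrt{I_0}$, and those within $3\rho$ of $S'$ contribute $\lesssim\La^{3/4}$. For any other mixed step $i$ there is a $j$ in an earlier block with $|Y_i-Y_j|\le10\rho$, and then $Y_j$ is within $13\rho$ of $S$. By the Markov property at $j$, these contribute
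\[
\lesssim\sum_{j<I}(j+1)^{-1/2}\sum_{i\text{ in a later block}}(i-j)^{-3/2}\lesssim\La^{1/2}.
\]

Couple the two test runs by Lemma \ref{l:runs}(b). At a far step the two environments agree in $B(Y_i,\rho)$. So far steps contribute a negligible amount to $H(\om,x)-H(0,x)$. By \eqref{xi}, mixed steps contribute $\lesssim\vt\La^{-0.05}$.

\emph{Part 3: passing to the twins.} Fix an unbroken $\alpha$ and a block $j$ with $j\La\ge I_0$. Condition on the test run from $(\om,x)$ up to the start $y$ of this block. By (P1), the current environment differs from $\om^\alpha$, in the relevant region, only within $2\rho$ of the other $S_{\alpha'}$ and of the earlier blocks. By Lemma \ref{l:runs}(b), the block can be coupled with a run from $(\om^\alpha,y)$ so that $\bar\xi_i$ is the same in both at every step which is clean for $\alpha$.

The error is negligible after averaging over $y$. This is because the twin is proper, only $y\in B(x_\alpha,3\La\rho)$ matter, and $\gamma^{*j\La}\le Cl^{-3}$. In the same way, block $j$ of the test run from $(0,x)$ can be replaced by a run from $(0,y)$.

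In the resulting expressions make two further changes.
\begin{enumerate}[--]
\item Replace the indicator of being clean for $\alpha$ by $\chi_i^\alpha$. This adds only mixed steps, so it costs $\lesssim\vt\La^{-0.05}$.
\item Replace $(1-q)^i\bar\xi_i$ by $(1-q)^{j\La}\,\bar{\mathbf m}_i\cdot\nabla w(x_\alpha)$. By \eqref{smooth} and \eqref{xi} this costs $\lesssim\vt\La^{-3/2}$ for each step with $\chi_i^\alpha=1$, and so $\lesssim\vt\La^{-1/2}$ in total.
\end{enumerate}
We arrive at
\begin{equation}\label{pair}
\Big|H(\om,x)-H(0,x)-\sum_{\alpha\text{ unbroken}}\nabla w(x_\alpha)\cdot\sum_yG(y-x)\,\mu_\alpha(y)\Big|\lesssim\vt\La^{-0.05},
\end{equation}
where
\[
\mu_\alpha(y):=\big(\bE_y^{\om^\alpha}-\bE_y^0\big)\sum_{i<\La}\bar{\mathbf m}_i\chi_i^\alpha,\qquad
G:=\sum_{j:\,I_0\le j\La<I}(1-q)^{j\La}\gamma^{*j\La}.
\]
We define $\mu_\alpha$ using the skeleton of the twin, so that it is a function of the twin alone.

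\emph{Part 4: symmetry.} Put $M_\alpha=\sum_y\mu_\alpha(y)$ if the twin is proper, and $M_\alpha=0$ otherwise. Reflection in the point $x_\alpha$ preserves the conditional law of the twin, preserves properness, and changes the sign of $M_\alpha$. Hence \emph{the $M_\alpha$ are martingale differences}.

The $3\rho$-neighbourhood of $S_\alpha$ has $\lesssim\La l^3$ sites, and counting measure is invariant for the $\gamma$-walk. So for every proper twin,
\[
|M_\alpha|\le\sum_y|\mu_\alpha(y)|\lesssim\vt l^4\La^2 .
\]
The sites with $|y-x_\alpha|>3\sqrt\La\rho$ contribute at most $\La^C\sqrt\eta\,\vt l^4$ to this sum. By (W1),
\[
G\lesssim l^{-3}\La^{-1.95},\qquad|\nabla G|\lesssim l^{-4}\La^{-2.9}.
\]
So replacing $G(y-x)$ by $G(x_\alpha-x)$ in \eqref{pair} costs $\lesssim\vt\La^{-0.4}$. The sum becomes $\sum_\alpha h(x_\alpha)\cdot M_\alpha$, where $h=G(\cdot-x)\nabla w$ satisfies
\[
|h|\lesssim l^{-4}\La^{-2.95},\qquad|\nabla h|\lesssim l^{-5}\La^{-3.9}.
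\]
Including the broken segments costs $\lesssim\vt\La^{-0.95}$.

Cover $B(8\rho')$ by $\lesssim\La^{0.45}$ deterministic cubes of side $\La^{0.85}l$. Replacing $h$ by a constant on each cube costs $\lesssim\vt\La^{-0.05}$. By thinness, $\lesssim\La^{0.7}$ segments start in each cube. Since $x_\alpha$ is known before the twin is drawn, Freedman's inequality applies to the sum of the $M_\alpha$ in a cube. W.o.p.\ each of these sums is $\lesssim\La^{0.35}\vt l^4\La^2$. This event involves neither $\varphi$ nor $x$. On it, the remaining sum is
\[
\lesssim\La^{0.45}\cdot\La^{0.35}\,\vt\La^2\cdot\La^{-2.95}=\vt\La^{-0.15}.
\]
The total is $\lesssim\vt\La^{-0.05}$. Since $n=\La^{a^2}$, this proves the lemma.
\end{proof}

\subsection{Conclusion}

Lemma \ref{l:exp} also applies to the walk which is relocated to a site of the empty environment and stopped at once. Subtracting this case from the general one, and using Lemma \ref{l:can} and $|H|\lesssim\La\vt$, we obtain for large $b$
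\[
\|d'(\om,x)\|_p\le2\delta\La^{-1/2}+\vt\La^{-1/25}+\La^2\vt\,(\La^C\sqrt\eta)^{1/p}\le\delta\La^{-1/50}\le\delta'.
\]
Take for $\tau$ the first admissible time with $d'>t$. Markov's inequality gives (H2) at level $k+1$. The second assertion of Lemma \ref{l:exp} gives \eqref{calm} in the same way.

For the empty environment, Lemma \ref{l:exp} gives $\|g'-g*K_g\|\lesssim\La\vt$. By \eqref{geo}, $\|g'-\gamma_L\|\lesssim\eta^3/\La$. The law $g'$ is supported in $B(\rho')$ and $\gamma_L$ has exponential tails on scale $L$. Hence $|l'/L-1|\lesssim\eta^3/\La$, and so $\|g'-\gamma_{l'}\|\lesssim\eta^3/\La$. This gives (H1) at level $k+1$, and completes the proof of Proposition \ref{p:ind}. \qed

\section{Proof of the theorems}\label{s:proof}

By Lemma \ref{l:base} and Proposition \ref{p:ind}, $(\mathrm H)_k$ holds for all $k$. We now work under $\bP$. All estimates below are uniform over $\varepsilon_0$-weak $r$.

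\subsection{Transience}

For $k\ge1$ and $z\in\Z^3$, let $\mathcal G_k(z)$ be the following event. As long as at most $n_{k+1}$ visits of level $k+1$ to $z$ have begun, at most $n_k$ visits of level $k$ to $z$ have begun, and the visited part of $B(z,\rho_{k+1})$ is covered by $\La_k^2n_k^3$ balls of radius $\rho_k$ centred at visited sites. By \eqref{calm} and Lemma \ref{l:none}, translated to $z$,
\begin{equation}\label{G}
\bP(\mathcal G_k(z)^c)\le\exp(-c\log^2\La_k).
\end{equation}
At any finite time, at most one visit to $z$ has begun at each sufficiently high level. Descending through the levels, we see that on $\bigcap_{k\ge j}\mathcal G_k(z)$ both conclusions hold at all times, for all $k\ge j$.

By the Borel--Cantelli lemma, there is almost surely a level with finitely many visits to $0$. If some site were visited infinitely often, then all sites would be, and there would be no such level. This proves Theorem \ref{t:main}(i).

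\subsection{The time spent in a ball}

\begin{lemma}\label{l:time}
For large $k$, w.o.p.\ the walk spends at most $l_k^2\La_k^{4a}$ units of time in any ball of radius $\rho_k$ before time $T:=\rho_k^3$.
\end{lemma}

\begin{proof}
Let $j$ be the least level with $\log\La_j\ge(\log\La_k)^{2/3}$. By \eqref{G}, the events $\mathcal G_i(z)$ hold for all $i\ge j$ and $z\in B(T)$ with probability at least $1-\exp(-c(\log\La_k)^{4/3})$. In this lemma and below we read ``w.o.p.'' with this weaker, still superpolynomial, bound.

Put $s=\rho_{j+1}=\La_k^{o(1)}$. On this event every ball of radius $s$ contains a site which is unvisited at time $T$. Also, since $L_k\le\La_k^{1/a}$, the number of visited sites in a ball of radius $\rho_k$ is at most
\[
C\rho_j^3\prod_{j\le i<k}\La_i^2n_i^3\le l_k^2\La_k^{3a+o(1)} .
\]
So it suffices to show that w.o.p.\ $\max\om_T<M:=\lceil s^{21}\log^2T\rceil=\La_k^{o(1)}$.

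Stop the walk at time $T$, or earlier if $\max\om$ reaches $M$. For $z\in B(T)$ put $\chi(y)=e^{-|y-z|/R}$, where $R=C_0s^4$. Let
\[
\mathcal E(\om)=\sum_{\{y,y'\}:\,y\sim y'}\tfrac12\big(\chi(y)+\chi(y')\big)\big(\om(y)-\om(y')\big)^2 .
\]
Joining each site to an unvisited site within distance $s$, and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{poinc}
\sum\chi\om^2\le Cs^4\,\mathcal E(\om).
\end{equation}
A move from $x$ increases $\mathcal E$ by at most
\[
2\chi(x)\sum_{y\sim x}\big(\om(x)-\om(y)\big)+C\chi(x)\Big(1+R^{-1}\om(x)+R^{-1}\sum_{y\sim x}\om(y)\Big).
\]
Since $r$ is non-decreasing, the conditional mean of $\om$ at the next site is at most the average of $\om$ over the neighbours. Also $\om_t(X(t+1))=\om_{t+1}(X(t+1))$. So the first term is at most the conditional mean of
\[
12\,\chi(X(t))\big(\om_t(X(t))-\om_{t+1}(X(t+1))\big).
\]
Sum over $t$, and sum the last expression by parts. For the final environment we obtain
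\[
\mathcal E(\om)\le C\sum\chi\om+CR^{-1}\sum\chi\om^2+12\,|\mathcal M|.
\]
Here $\mathcal M$ is a martingale whose increment at time $t$ is bounded by $M\chi(X(t))$. Its predictable variance is at most $M^2\sum\chi\om\le CM^3R^3$. So w.o.p.\ $|\mathcal M|\le C(MR)^{3/2}\log T$ for all $z\in B(T)$.

For large $C_0$, the second term on the right is absorbed by \eqref{poinc}. If $\om(z)=M$ for some $z$, it follows that
\[
M^2\le Cs^4\big(MR^3+(MR)^{3/2}\log T\big).
\]
This gives $M\le Cs^{20}\log^2T$, which is false.
\end{proof}

\subsection{Law of large numbers and invariance principle}

Cut the walk into consecutive $k$-steps, and let $t_k(i)$ be the time at which the $i$-th one ends. We again drop the index $k$ from $\La,l,\rho,\eta$. By Lemma \ref{l:runs}, with probability at least $1-\La^C\eta$ the first $\La^4$ points of the skeleton form a $\gamma_l$-walk. By Lemma \ref{l:time}, for large $k$, w.o.p.\ each of these steps lasts at most $l^2\La^{4a}$; note that $\La^4l^2\La^{4a}<T$.

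Let $\psi$ be a function of the environment on $B(\rho)$ with $|\psi|\le1$, and write $\psi_t=\psi(\om_t(X(t)+\cdot))$. Define a finite measure $\theta_k$ on environments by
\[
\theta_k(\psi)=\frac1{\La l^2}\,\bE\sum_{t<t_k(\La)\wedge l^2\La^{1+4a}}\psi_t .
\]
Its total mass is at most $2\La^{4a}$.

\begin{lemma}\label{l:lln}
For large $k$ and $\La^{3/2}\le j\le\La^4$, with probability at least $1-\La^{-1/5}$,
\[
\max_{i\le j}\Big|\sum_{t<t_k(i)}\psi_t-\theta_k(\psi)\,i\,l^2\Big|\le\La^{-1/8}j\,l^2 .
\]
\end{lemma}

\begin{proof}
Divide the walk into segments of $\La$ steps. Couple each with a twin, as in Lemma \ref{l:can}. By Lemma \ref{l:runs}(b) and (c), all couplings succeed with probability at least $1-\La^C\eta$.

A step which starts farther than $4\rho$ from the skeletons of the earlier segments contributes the same amount to $\sum\psi_t$ in the segment and in its twin. By (W3) and (W4), each segment has $\lesssim\sqrt\La$ other steps. Lemma \ref{l:time} applies to the twins too. So the sums over a segment and over its twin differ by $\lesssim l^2\La^{1/2+4a}$.

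The sums over the twins, truncated as in the definition of $\theta_k$, are independent and identically distributed. They have mean $\theta_k(\psi)\La l^2$ and are bounded by $2l^2\La^{1+4a}$. W.o.p.\ the truncation has no effect. Kolmogorov's inequality finishes the proof.
\end{proof}

Let $j'=\lceil\La_{k+1}^{3/2}\rceil$. With probability tending to $1$, the first $j'$ steps of level $k+1$ contain no hard stop and no ineligible index, and consist of $j'\La^2(1+O(\La^{-1/2}))$ steps of level $k$. This number is less than $\La^4/2$. Also $l_{k+1}=\La l(1+O(\eta))$. Applying Lemma \ref{l:lln} at both levels, we find that
\begin{equation}\label{cauchy}
|\theta_{k+1}(\psi)-\theta_k(\psi)|\le\La_k^{-1/9}
\end{equation}
for all $k\ge k_1$ and all $\psi$ as above, where $k_1$ does not depend on $r$. So the marginals of $\theta_k$ on each finite set of sites converge in total variation. The limits are consistent and define a finite measure $\theta_\infty$. Put $\theta=\theta_\infty(1)$.

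For constant $r$, Wald's identity gives $\bE\,t_k(\La)=\La l^2$. The truncation is negligible, by Lemma \ref{l:time} and the exponential tails of exit times. So in this case $\theta_k(1)\to1$. For fixed $k$, the number $\theta_k(1)$ tends to its value for constant $r$ as $\varepsilon_0\to0$. As \eqref{cauchy} is summable uniformly in $r$, it follows that $\theta\to1$ as $\varepsilon_0\to0$. We decrease $\varepsilon_0$ so that $\theta\in[1/2,2]$.

\begin{proof}[Proof of Theorem \ref{t:main}(ii)]
Given $N$, let $k$ be the largest level with $l_k^2\La_k^{3/2}\le N$. Then $\La^{3/2}\le N/l^2\le\La^{3.6}$. For any constant $A\ge1$, Lemma \ref{l:lln} with $\psi=1$ gives
\[
N^{-1}\max_{i\le AN/l^2}|t_k(i)-\theta\,i\,l^2|\to0\quad\text{in probability.}
\]
With probability tending to $1$, the points $X(t_k(i))$ form a $\gamma_l$-walk. This is a rate one simple random walk observed at times $il^2+o(N)$. Between these times $X$ moves by at most $\rho=o(\sqrt N)$. Donsker's theorem gives the result, with $\sigma^2=1/(3\theta)$.
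\end{proof}

\begin{proof}[Proof of Theorem \ref{t:env}]
Put $\mu=\theta_\infty/\theta$. Choose $k$ as above, and apply Lemma \ref{l:lln} to $\psi$ and to $1$, at $i=\lfloor N/(\theta l^2)\rfloor$. This gives the stated convergence.

Let $\Pi$ be the transition operator of the environment seen from the walker. Then $\Pi\psi$ is also bounded and depends on finitely many coordinates. The averages of $\psi$ and of $\Pi\psi$ along the walk differ by the average of bounded martingale differences and a boundary term. Hence $\int\Pi\psi\,d\mu=\int\psi\,d\mu$, and $\mu$ is stationary.
\end{proof}

\end{document}
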